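# The Bashicu matrix system measures second-order arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bashicu matrix system (BMS) is a well-order of integer matrices generated by a single copying rule. We prove that its order type is the proof-theoretic ordinal of full second-order arithmetic $\mathsf Z_2$. Its well-foundedness is equivalent to $\Pi^1_1$-reflection for $\mathsf Z_2$. Termination of the associated Goodstein-type process is equivalent to the 1-consistency of $\mathsf Z_2$. The proof extends the base-insertion idea of the fractal Goodstein principle and uses it to execute second-order proofs inside matrices.

## 1. Introduction

### The system

A *matrix* $A$ is a finite sequence of columns in $\mathbb N^N$. Rows and columns are numbered from $0$, and $A(j,m)$ is the entry in column $j$ and row $m$. We refer to columns by their positions. Zero rows at the bottom are ignored.

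Put $i<_{-1}j$ if $i<j$. For $m\ge0$, the *$m$-parent* of $j$ is the largest $i<_{m-1}j$ with $A(i,m)<A(j,m)$, if there is one. The *$m$-ancestor* relation $<_m$ is the transitive closure of the $m$-parent relation. Thus $<_m$ is contained in $<_{m-1}$. We write $\le_m$ for its reflexive closure.

Let $t$ be the last column of $A$ and let $n\in\mathbb N$. If $t$ has no parent, the *expansion* $A[n]$ is obtained by deleting $t$. Otherwise let $h$ be the largest row in which $t$ has a parent, let $r$ be that parent, and put
$$B=[r,t),\qquad \delta_m=A(t,m)-A(r,m).$$
Then $A[n]$ consists of the columns before $r$, followed by $n+1$ copies of $B$. For $x\in B$ and $q\le n$, the copy $x^q=x+q(t-r)$ has entries
$$A[n](x^q,m)=\begin{cases}A(x,m)+q\delta_m&\text{if }m<h\text{ and }r\le_m x,\\ A(x,m)&\text{otherwise.}\end{cases}$$
For example, $(0,0)(1,1)(2,2)[2]=(0,0)(1,1)(2,1)(3,1)$. In every case, $A[0]$ is $A$ without its last column.

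Let $M_N=(0,\dots,0)(1,\dots,1)$, with $N$ rows. A matrix is *standard* if it is obtained from some $M_N$ by expansions. BMS is the set of standard matrices, with $A'<A$ if $A'$ is obtained from $A$ by a nonempty sequence of expansions. The system is due to BashicuHyudora; this is the version known as BM4 [12].

### Previous results

Hunter [12] proved that BMS is a well-order. Write $|\mathrm{BMS}|$ for its order type. She left open whether it is large enough for an ordinal analysis of $\mathsf Z_2$ [12, §3]. The best proved lower bound I know comes from the two-row matrices, whose order type is the ordinal of $\Pi^1_1\text{-}\mathsf{CA}_0$. This is 2018 work of the pseudonymous "P-adic-loving bot", as reported in [12]. Carlson [7, §13] conjectured a related description of the ordinal of $\mathsf Z_2$ by patterns of resemblance.

Arai [1] has given an ordinal analysis of $\mathsf Z_2$ using an elaborate system of collapsing functions. Towsner [16] has developed another approach. Neither concerns BMS.

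Goodstein principles are known to be independent of $\mathsf{PA}$ [13], of Kripke–Platek set theory [8, 9], and of $\mathsf{ID}_2$ [10]. Hydra games for stronger theories were designed by Buchholz [6] and Arai [2].

### New results

Let $|\mathsf Z_2|$ be the supremum of the order types of the primitive recursive orders that $\mathsf Z_2$ proves to be well-orders. Let $\mathrm{WF}(\mathrm{BMS})$ say that there is no infinite sequence of expansions starting from a standard matrix.

**Theorem 1.** $|\mathrm{BMS}|=|\mathsf Z_2|$.

**Theorem 2.** Over $\mathsf{ACA}_0$, $\mathrm{WF}(\mathrm{BMS})$ is equivalent to the statement that every $\Pi^1_1$ sentence provable in $\mathsf Z_2$ is true.

**Theorem 3.** Fix a primitive recursive function $g$, for example $g(i)=0$ or $g(i)=i$. The following are equivalent over $\mathsf{PA}$.

1. For every standard $A_0$, the sequence $A_{i+1}=A_i[1+g(i)]$ reaches the empty matrix.
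2. $\mathsf Z_2$ is 1-consistent: every $\Sigma^0_1$ sentence it proves is true.

In particular, (1) is true but unprovable in $\mathsf Z_2$. The number of steps is not bounded by any provably total recursive function of $\mathsf Z_2$.

The new content is the lower bound in each theorem. The upper bounds come from Hunter's argument, which we include in order to track the axioms it uses.

### Method

We use two ideas from the fractal Goodstein principle of Fernández-Duque and Weiermann [8, §7].

The first is to simulate impredicativity by base change. They insert a new base above everything constructed so far, so that all earlier objects become available as digits. Here the role of a base is played by the first column of a block that holds a suspended proof. Copying the block to the end of the matrix moves this base above all existing objects, and the proof can then take those objects as arguments.

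The second is to separate termination from independence. Termination uses an ordinal assignment. Independence uses an unrelated interpretation, which need not be monotone, along a chosen descent that the actual process dominates. Our second interpretation attaches proofs to columns, rather than ordinals.

We treat comprehension by remembered guesses and backtracking. This device is related to Berardi–Bezem–Coquand [5] and to the classical call-by-need machines of [3, 11].

## 2. Copying in matrices

The *$m$-chain* of $j$ consists of $j$ and its $m$-ancestors, read from right to left. By definition, it is obtained by scanning the $(m-1)$-chain of $j$ and keeping the *records*: the columns whose entry in row $m$ is strictly below all entries scanned before.

The next lemma is essentially Hunter's description of ancestors in an expansion [12].

**Lemma 4.** Let $t,h,r,B$ be as in the definition of $A[n]$. For $x\in B$ and $q\le n$, the $m$-chain of $x^q$ in $A[n]$ consists of:

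- **(a)** the columns $y^q$ with $y\in B$ and $y\le_m x$;
- **(b)** provided $m<h$ and $r\le_m x$, the columns $y^p$ with $p<q$, $y\in B$ and $y<_m t$;
- **(c)** the columns $y<r$ with $y<_m x$.

The relations in (a)–(c) are those of $A$.

*Proof.* We use induction on $m$. The case $m=-1$ is trivial. For $m\ge0$, scan the $(m-1)$-chain of $x^q$, which is known by induction.

*Case 1: $m<h$ and $r\le_m x$.* Every $y\in B$ on the $(m-1)$-chain of $x$ satisfies $r\le_m y$, because $r$ remains a record when the scan starts at $y$. The same holds on the chain of $t$, since $r<_m t$.

So all entries in part (a) of the scan are raised by $q\delta_m$. The records there are the copies of those for $x$, and the last is $r^q$. If $q>0$, its entry is $A(t,m)+(q-1)\delta_m$. The scan continues through the columns $y^{q-1}$ with $y<_{m-1}t$, all raised by $(q-1)\delta_m$. The records there are the copies of those for $t$, and the last is $r^{q-1}$. Repeating this, we reach $r$ as a record. From there on the scan agrees with that of $x$ in $A$.

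*Case 2: otherwise.* No $y\in B$ with $y\le_m x$ is raised in row $m$, and no entry is lowered. So part (a) has the same records, and the same minimum $\mu$, as the scan of $x$ within $B$.

If part (b) of the $(m-1)$-chain is present, then $m\le h$ and $r\le_{m-1}x$. The latter gives $\mu\le A(r,m)$. The former gives $r<_m t$, so every $y\in B$ with $y<_{m-1}t$ has $A(y,m)\ge A(r,m)$. Hence part (b) contains no record. Part (c) is then scanned as in $A$. ∎

An expansion copies from one particular ancestor of the last column. The next lemma allows us to copy from any ancestor. The map $\pi$ is our base change.

**Lemma 5.** Let $t$ be the last column of $A$, and suppose $r<_k t$ with $k\ge0$. Define
$$\pi(x)=x\quad(x<r),\qquad \pi(x)=x+t-r\quad(r\le x<t).$$
One can compute a nonempty sequence of expansions, with indices $0$ and $1$, leading from $A$ to a matrix $A'$ such that:

1. the columns before $t$ are unchanged;
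2. if $x<_m y<t$ in $A$, then $\pi(x)<_m\pi(y)$ in $A'$;
3. if $m<k$ and $x<_m t$ in $A$, then $x<_m t$ in $A'$.

*Proof.* Let $h\ge k$ be the largest row in which $t$ has a parent, and let $s$ be that parent. Column $t$ of $A[1]$ is $s^1$. By Lemma 4, for $m<h$ it has the same $m$-ancestors as column $t$ of $A$. Its $h$-ancestors are the old ones with $s$ removed.

If $(h,s)=(k,r)$, take $A'=A[1]$. Item 2 follows from parts (a) and (c) of Lemma 4.

Otherwise, delete the columns after $t$ from $A[1]$, using index $0$. The columns before $t$ and the $m$-ancestors of $t$ for $m<k$ are unchanged, and still $r<_k t$. The vector that lists the number of ancestors of $t$ in each row has decreased lexicographically in the finite set $\{0,\dots,t\}^N$. So repeating this operation eventually leads to the first case. ∎

**Lemma 6.** Let $A_0,\dots,A_\ell$ be a sequence of expansions with all indices at least $1$, where $A_\ell$ is empty. Then every sequence of expansions from $A_0$ with indices $0$ and $1$ has at most $\ell$ steps.

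*Proof.* Every initial segment $P$ of $A_i$ equals $A_j$ for some $j\ge i$. Indeed, take the last $j\ge i$ such that $P$ is an initial segment of $A_j$. If it were a proper one, it would also be an initial segment of $A_{j+1}$.

For $i<\ell$, both $A_i[0]$ and $A_i[1]$ are initial segments of $A_{i+1}$. So both occur later than $A_i$ in the given sequence, and the lemma follows by induction. ∎

## 3. The upper bound

Let $\mathsf{ZFC}^-$ be set theory without power set, with collection. We use the following standard facts.

- $\mathsf{ZFC}^-$ is conservative over $\mathsf Z_2$ for $\Pi^1_1$ sentences [15, §§VII.3–6]. The proof is by interpretation and can be verified in $\mathsf{PA}$.
- For each fixed $n$, $\mathsf{ZFC}^-$ proves that there are arbitrarily large admissible $\alpha$ with $L_\alpha\prec_{\Sigma_n}L$. This is the reflection theorem.
- Uniformly in admissible levels of $L$ above $\omega$, the map $\xi\mapsto L_\xi$ and satisfaction in set structures are $\Delta_1$ [4]. For $n\ge1$, the statement $L_\xi\prec_{\Sigma_n}V$ is $\Pi_n$ in those levels [14].

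**Proposition 7** (after Hunter). For each $N$, $\mathsf Z_2$ proves that there is no infinite sequence of expansions of $N$-row matrices. This assertion about all $N$ is provable in $\mathsf{PA}$.

*Proof.* Work in $\mathsf{ZFC}^-$. Write $\alpha\lhd_m\beta$ if $\alpha<\beta$ and $L_\alpha\prec_{\Sigma_{m+1}}L_\beta$. A *labelling* of $A$ is a strictly increasing map $\lambda$ from its columns to admissible ordinals above $\omega$ such that $i<_m j$ implies $\lambda(i)\lhd_m\lambda(j)$ for each row $m$. By reflection, every $N$-row matrix has a labelling.

Let $\lambda$ label $A$, whose last column is $t$. It suffices to show that $A[n]$ has a labelling with all values below $\lambda(t)$. The least possible last label then decreases along any sequence of expansions.

If $t$ has no parent, restrict $\lambda$. Otherwise take $h,r,B$ as in the definition of $A[n]$, and put $\alpha=\lambda(r)$ and $\beta=\lambda(t)$. We construct labellings $\lambda_n$ of $A[n]$ that agree with $\lambda$ before $r$ and satisfy $\lambda_n(x^n)=\lambda(x)$ for $x\in B$. For $\lambda_0$, restrict $\lambda$.

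Given $\lambda_n$, the structure $L_\beta$ satisfies:

> There are ordinals $\xi_x$, for $x\in B$, such that replacing each $\lambda_n(x^n)$ by $\xi_x$ gives a labelling of $A[n]$, and $L_{\xi_x}\prec_{\Sigma_{m+1}}V$ whenever $m<h$ and $x<_m t$.

The ordinals $\lambda(x)$ are witnesses. The statement is $\Sigma_{h+1}$, and its parameters, the labels before $r^n$, are below $\alpha$. Since $\alpha\lhd_h\beta$, it holds in $L_\alpha$. Take witnesses $\xi_x$ there. Define $\lambda_{n+1}$ by keeping the labels before $r^n$ and putting
$$\lambda_{n+1}(x^n)=\xi_x,\qquad \lambda_{n+1}(x^{n+1})=\lambda(x).$$

It remains to check the ancestors of the columns $x^{n+1}$. Those in parts (a) and (c) of Lemma 4 are handled by $\lambda$. In part (b) we have $m<h$, $r\le_m x$, and an ancestor $y^p$ with $y<_m t$. If $p=n$, then $\xi_y\lhd_m\alpha$, and either $\alpha=\lambda(x)$ or $\alpha\lhd_m\lambda(x)$. If $p<n$, then $y^p<_m x^n$, so $\lambda_n(y^p)\lhd_m\lambda_n(x^n)=\lambda(x)$.

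Only the instance of reflection depends on $N$. So these proofs are generated primitive recursively from $N$. ∎

## 4. A calculus for second-order arithmetic

### Formulas

Fix finitely many primitive recursive function symbols, including $S,+,\times$ and all symbols used in their definitions. Add a unary symbol $f$, which acts as a free function variable. We read $\mathsf Z_2$ in this language, with comprehension for all formulas.

*Number terms* are number variables and numerals. *Set terms* are set variables and set constants. Set constants and nonzero numerals will only be needed in Section 5. The *atoms* are
$$a=b,\qquad F(\bar a)=b,\qquad a\in X.$$
Thus function symbols occur only through their graphs. A *literal* is an atom or a negated atom.

A *formula* is a literal or a *compound formula* $\langle\bar x\mid\Delta\rangle$. Here $\Delta$ is a finite set of formulas and $\bar x$ is a possibly empty list of variables of either sort. Its meaning is
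$$\neg\exists\bar x\,\textstyle\bigwedge\Delta .$$
This one connective expresses negation, conjunction and both kinds of quantifier. We identify formulas that differ only in their bound variables. We write $\Delta(\bar c)$ for the result of substituting $\bar c$ for $\bar x$.

Literals have *rank* $0$. The rank of $\langle\bar x\mid\Delta\rangle$ is one more than the largest rank in $\Delta$, where $\max\varnothing=0$.

Consider the equality axioms, uniqueness of function values, the successor axioms, and the defining equations of the primitive recursive symbols. They can be written as finitely many sentences $\neg\exists\bar x\bigwedge\Lambda$, where $\Lambda$ is a set of literals. For instance, $x+0=x$ gives $\Lambda=\{x+0=y,\ y\ne x\}$. Call a set *forbidden* if it is one of the following:

- a substitution instance of such a $\Lambda$;
- a pair $\{P,\neg P\}$, with $P$ an atom;
- a singleton consisting of a false closed number literal without $f$.

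No forbidden set is satisfiable over the standard numbers, however $f$ and the set terms are interpreted. The remaining axioms of $\mathsf Z_2$ are totality of the functions, comprehension, and the induction axiom for sets.

### Derivations

A *declaration* is an expression $\mathrm{Def}(X,\varphi)$, where $\varphi(y)$ is a compound formula with a distinguished number variable $y$, which the declaration binds. It means $X=\{y:\neg\varphi(y)\}$. Declarations never occur inside formulas. A *sequent* is a finite set of formulas and declarations.

Fix a *goal* $\Theta(\bar y)$: a finite set of number literals containing no numeral other than $0$. A sequent $\Gamma$ is read as "$\Gamma$ implies $\exists\bar y\bigwedge\Theta$".

A *derivation* is a finite tree of sequents, labelled with the rules used. A leaf $\Gamma$ must satisfy one of the following.

- **Stop.** $\Gamma$ includes an instance of $\Theta$.
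- **Clash.** $\Gamma$ includes a forbidden set.
- **Call.** $\Gamma$ contains some $\langle\bar x\mid\Delta\rangle$ and includes an instance $\Delta(\bar c)$.
- **Ind.** $\Gamma$ contains $0\in X$, $b\notin X$ and $\langle x,y\mid S(x)=y,\ x\in X,\ y\notin X\rangle$, for some terms $b,X$.

An inner node $\Gamma$ has premises according to one of the following rules.

| Rule | Premises | Conditions |
|---|---|---|
| **Split** | $\Gamma,P$ and $\Gamma,\neg P$ | $P$ an atom |
| **Val** | $\Gamma,\ F(\bar a)=y$ | $y$ fresh |
| **Cut** | $\Gamma,\Delta$ and $\Gamma,\langle\bar x\mid\Delta\rangle$ | $\bar x$ fresh |
| **New** | $\Gamma,\mathrm{Def}(X,\varphi)$ | $X$ fresh, and not in $\varphi$ |
| **In** | $\Gamma,\Delta$ | $\mathrm{Def}(X,\varphi)$ and $a\in X$ are in $\Gamma$; $\varphi(a)=\langle\bar x\mid\Delta\rangle$; $\bar x$ fresh |
| **Out** | $\Gamma,\varphi(a)$ | $\mathrm{Def}(X,\varphi)$ and $a\notin X$ are in $\Gamma$ |

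The fresh variables are eigenvariables. They count as bound in the subtree where they are introduced, and are renamed as necessary. A derivation is *closed* if no other variable occurs free in it. Substituting constants (numerals or set constants) for free variables preserves derivations and ranks. Let $|d|$ be the number of nodes of $d$.

**Lemma 8.** If $\mathsf Z_2\vdash\exists\bar y\bigwedge\Theta$, then the empty sequent has a closed derivation without set constants. If $f$ does not occur in $\Theta$, the derivation can be chosen without Ind.

*Proof.* For now use only variables and $0$ as terms, and allow free variables. Suppose that $\varnothing$ is underivable. Build an increasing sequence of underivable sequents by repeatedly applying an inner rule backwards and choosing an underivable premise. Arrange that every rule instance that becomes applicable is eventually treated, up to the choice of eigenvariables. Let $H$ be the union. No finite subset of $H$ is a leaf.

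Form a two-sorted structure on the terms, in which an atom is true exactly when it belongs to $H$. By induction on rank, every formula is true exactly when it belongs to $H$. For literals this follows from Split and Clash. If $\langle\bar x\mid\Delta\rangle\in H$, then by Call no instance of $\Delta$ is included in $H$. If $\langle\bar x\mid\Delta\rangle\notin H$, then by Cut some instance is.

The basic axioms hold by Clash; in particular we can factor out equality. Totality holds by Val, and induction by Ind. Comprehension holds by New, In and Out, since every formula is equivalent to the negation of a compound formula. By Stop, $\exists\bar y\bigwedge\Theta$ fails. This contradicts the hypothesis.

To close the derivation, replace its free number variables by $0$. Replace its free set variables by one new variable, introduced by New at the root with a parameter-free formula, and add that declaration to all the old sequents.

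For the last assertion, let $T$ be $\mathsf Z_2$ without induction. In $T$, restrict number quantifiers to the intersection of all sets that contain $0$ and are closed under $S$. By comprehension, this class satisfies induction for all formulas, so it is closed under the primitive recursive symbols. Reading $f$ as $S$, we obtain an interpretation of $\mathsf Z_2$. An existential sentence follows from its restricted version, so $T\vdash\exists\bar y\bigwedge\Theta$. Now repeat the argument without Ind. ∎

This proof works in $\mathsf{ACA}_0$, because $H$ is arithmetical and supplies the satisfaction relation. The lemma is an arithmetical statement, so it is also provable in $\mathsf{PA}$.

## 5. Running a derivation inside a matrix

Fix $K\ge1$. In this section all formulas, including those in declarations, have rank at most $K$. Matrices have rows $0,\dots,K+1$. There is a set constant $Z_z$ for each column position $z$.

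We interpret $f$ by a partial function on $\mathbb N$. A closed number literal is *correct* if it is true and any value of $f$ it mentions is defined.

We shall execute a derivation from its root upwards. At a Cut we suspend the left premise and continue with the right one. When first asked whether $n\in Z_z$, we guess "no" and suspend the "yes" branch. At a Call we resume a suspended branch, in a copy provided by Lemma 5.

### Stores

A derivation $d$ *fits at* $u$ if the columns $u,\dots,u+2|d|-1$ exist and form a $<_K$-chain. If $d$ contains Ind, we require them to form a $<_{K+1}$-chain.

A *store* over a matrix consists of finitely many cells and suspensions.

A **cell** sits at a column $z$, with at most one cell per column. It consists of:

- a compound formula $\varphi_z(y)$ with no free variable except $y$;
- a finite set $I_z\subseteq\mathbb N$;
- a tuple of constants $\bar c_{z,n}$ for each $n\in I_z$.

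A **suspension** is a tuple $(\psi,r,\Gamma,e,v)$. Here $\psi=\langle\bar x\mid\Delta\rangle$ is a closed formula, $r<v$ are columns, $\Gamma$ is a closed sequent, and $e$ is a derivation. Its *formula* is $\psi$, its *base* is $r$, and it *ends* at column $v+2|e|-1$. It is marked as one of two kinds.

- A **lemma**: $e$ derives $\Gamma\cup\Delta$ and has no free variables except $\bar x$.
- A **guess for $(r,n)$**: $r$ is a cell, $\psi=\varphi_r(n)$, and $e$ is a closed derivation of $\Gamma\cup\{n\in Z_r\}$.

An expression *lies below* $p$ if each set constant in it is $Z_z$ for a cell $z<p$.

A column $p$ **supports** the following closed formulas and declarations:

- every correct number literal;
- $n\in Z_z$, if $z<p$ is a cell and $n\in I_z$;
- $n\notin Z_z$, if a guess for $(z,n)$ ends before $p$;
- $\mathrm{Def}(Z_z,\varphi_z)$, if $z$ is a cell and $z<_K p$;
- a compound formula $\psi$ of rank $k$, if some suspension with formula $\psi$ ends before $p$ and has its base $r<_k p$.

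A column supports a set if it supports every member. Support at $p$ depends only on the columns up to $p$, and it is preserved when cells or suspensions are added. Since each $<_k$ with $k\le K$ is transitive and contains $<_K$, we also have:

**(P)** If $p<_K q$, then $q$ supports everything that $p$ supports.

A store is **valid** if it satisfies these conditions.

- **(V1)** For each cell $z$, the formula $\varphi_z$ lies below $z$. If $n\in I_z$ and $\varphi_z(n)=\langle\bar x\mid\Delta\rangle$, then $\bar c_{z,n}$ lies below $z$ and $z$ supports $\Delta(\bar c_{z,n})$.
- **(V2)** For each suspension $(\psi,r,\Gamma,e,v)$, the formula $\psi$ lies below $r$, the derivation $e$ lies below $v$ and fits at $v$, and $v$ supports $\Gamma$. For a lemma, moreover, $r<_K v$.
- **(V3)** There is at most one guess for each $(z,n)$, and there is none if $n\in I_z$.

A **state** consists of a matrix $A$, a valid store over $A$, a closed derivation $d$ and a column $u$, such that:

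- $d$ lies below $u$ and fits at $u$;
- $u$ supports the root sequent of $d$;
- all cells are before $u$, and all suspensions end before $u$.

### The step

**Proposition 9.** For every state, one of the following holds.

1. $d$ is a Stop leaf, and hence $\Theta$ has a correct instance.
2. The root rule of $d$ asks for a value $f(q)$ that is undefined.
3. We can compute a next state, with matrix $A'$ and derivation $d'$, using at most one value of $f$. Either $A'=A$ and $|d'|<|d|$, or $A'$ is obtained from $A$ by a nonempty sequence of expansions.

If Ind occurs nowhere in the state, the same holds for the next state, and only the indices $0$ and $1$ are used.

*Proof.* Let $\Gamma$ be the root sequent of $d$. Let $d_0$ and $d_1$ be its immediate subderivations, where present, in the order of the table. Components not mentioned below stay unchanged.

**Stop.** Supported number literals are correct, so alternative 1 holds.

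**Clash.** This case cannot occur. Extend $f$ to a total function and interpret each $Z_z$ by $I_z$. By (V3), every supported literal is then true.

**Val, or Split on a number atom.** Compute the required value, unless alternative 2 holds. For Val, substitute it for the eigenvariable in $d_0$. For Split, pass to the premise whose new literal is correct.

**Split on $n\in Z_z$.** Here $z<u$ is a cell. If $n\in I_z$, pass to $d_0$. If there is a guess for $(z,n)$, pass to $d_1$. Otherwise add the guess
$$(\varphi_z(n),z,\Gamma,d_0,u)$$
and pass to $d_1$ at $u'=u+2|d_0|$. Column $u'$ supports $\Gamma$ by (P), and it supports $n\notin Z_z$ by the new guess.

**Cut on $\psi$.** Add the lemma $(\psi,u,\Gamma,d_0,u+1)$ and pass to $d_1$ at $u'=u+1+2|d_0|$. The formula $\psi$ lies below $u$ because $d$ does. Both $u+1$ and $u'$ support $\Gamma$ by (P). Since $u<_K u'$, the new lemma makes $u'$ support $\psi$.

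**New, with declaration $\mathrm{Def}(X,\varphi)$.** Add a cell at $u$ with $\varphi_u=\varphi$ and $I_u=\varnothing$. Substitute $Z_u$ for $X$ in $d_0$, and continue at $u+1$. This column supports $\Gamma$ and the new declaration, since $u<_K u+1$.

In these three cases, the columns used all belong to the $2|d|$ columns reserved for $d$. This gives the required ancestor relations and shows that the derivations fit.

**In.** Column $u$ supports $\mathrm{Def}(Z_z,\varphi_z)$ and $n\in Z_z$. Thus $z<_K u$ and $n\in I_z$. Write $\varphi_z(n)=\langle\bar x\mid\Delta\rangle$. By (V1) and (P), $u$ supports $\Delta(\bar c_{z,n})$. Pass to $d_0$, with $\bar c_{z,n}$ substituted for $\bar x$.

**Out.** Column $u$ supports $\mathrm{Def}(Z_z,\varphi_z)$ and $n\notin Z_z$. Thus $z<_K u$, and a guess for $(z,n)$ ends before $u$. This guess has formula $\varphi_z(n)$ and base $z$, so $u$ supports $\varphi_z(n)$. Pass to $d_0$.

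**Ind.** The sequent $\Gamma$ contains $0\in Z_z$, some $b\notin Z_z$, and the formula saying that $Z_z$ is closed under successor. Since $b$ is a numeral, $\Gamma$ has a closed derivation $d'$ without Ind, as follows. If $b=0$, use Clash. Otherwise split on all atoms $i\in Z_z$ with $0<i<b$. Each branch then contains $i\in Z_z$ and $j\notin Z_z$ for some consecutive numerals $i,j$. Split on $S(i)=j$, and finish by Call on the positive side and Clash on the negative side.

Since $d$ fits at $u$, we have $u<_{K+1}u+1$. Delete the columns after $u+1$ and expand with index $2|d'|$. In this expansion $h=K+1$ and $B=\{u\}$. By Lemma 4(b), the copies of $u$ form a $<_K$-chain, so $d'$ fits at $u$. The columns up to $u$ are unchanged. Pass to $d'$.

**Call.** The sequent $\Gamma$ contains $\psi=\langle\bar x\mid\Delta\rangle$, of rank $k$, and includes $\Delta(\bar c)$, where $\bar c$ lies below $u$. Since $u$ supports $\psi$, there is a suspension
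$$E=(\psi,r,\Gamma_E,e,v)$$
that ends before $u$ and has $r<_k u$. Choose the first one.

*The new matrix.* Delete the columns after $u$, and apply Lemma 5 to $r<_k u$. This gives $A'$ and $\pi$, with $\pi(r)=u$. Let $\pi$ act on expressions by $Z_z\mapsto Z_{\pi(z)}$. It fixes every expression lying below $r$, and in particular it fixes $\psi$.

*The new store.* Keep the whole old store. Add the $\pi$-images of:

- all cells in $[r,v)$;
- all suspensions that have base at least $r$ and end before $v$.

Note that $E$ itself is not copied. If $E$ is a guess for $(r,n)$, also put $n$ into the set $I_u$ of the new cell $u=\pi(r)$, with $\bar c_{u,n}=\bar c$.

We need two claims.

*Claim A. In the new matrix and store, $u$ supports $\Delta(\bar c)$.*

It did so before. The members of $\Delta(\bar c)$ are formulas of rank below $k$, and none is a declaration. Their support therefore uses only the old store and relations $x<_m u$ with $m<k$. These relations are preserved by Lemma 5(3).

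*Claim B. Let $r\le p\le v$. If an expression lay below $p$, its $\pi$-image lies below $\pi(p)$. If $p$ supported $\chi$, then $\pi(p)$ supports $\pi\chi$.*

Each old cell $z<p$ has a counterpart at $\pi(z)$, with formula $\pi\varphi_z$ and with $I_{\pi(z)}\supseteq I_z$. The counterpart is its copy if $z\ge r$. It is the cell itself if $z<r$, since $\pi$ then fixes $z$ and $\varphi_z$.

Likewise, consider an old suspension that ends before $p$, with formula $\psi'$ and base $r'$. It has a counterpart that ends before $\pi(p)$, with formula $\pi\psi'$ and base $\pi(r')$. The counterpart is its copy if $r'\ge r$. It is the suspension itself if $r'<r$, since $\psi'$ lies below $r'$ and is then fixed by $\pi$. The counterpart of a guess for $(z,j)$ is a guess for $(\pi(z),j)$.

Finally, $\pi$ preserves all ancestor relations by Lemma 5(2). Each clause in the definition of support is therefore preserved, which proves Claim B.

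*The new store is valid.* Old items still satisfy (V1) and (V2), because the columns before $u$ are unchanged. Copied items satisfy them by Claim B and Lemma 5(2). Every copied guess has a copied cell as its base, and $\pi$ is injective, so copying preserves (V3).

It remains to check the extra element $n\in I_u$ when $E$ is a guess. We have $\varphi_u=\pi\varphi_r=\varphi_r$, so $\varphi_u(n)=\psi$. Hence (V1) follows from Claim A. The only old guess for $(r,n)$ was $E$, which was not copied. Hence there is no guess for $(u,n)$, and (V3) holds.

*The new derivation.* Put $u'=\pi(v)$. All cells are before $u'$, and all suspensions end before $u'$. The columns reserved for $e$ lie in $[r,u)$, so $\pi e$ fits at $u'$. By Claim B, $\pi e$ lies below $u'$, and $u'$ supports $\pi\Gamma_E$.

If $E$ is a guess for $(r,n)$, put $d'=\pi e$. Its root sequent is $\pi\Gamma_E\cup\{n\in Z_u\}$. Column $u'$ supports this, because $n\in I_u$.

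If $E$ is a lemma, obtain $d'$ by first applying $\pi$ to $e$ and then substituting $\bar c$ for $\bar x$. It is closed and lies below $u'$. Since $\pi$ fixes $\psi$, its root sequent is $\pi\Gamma_E\cup\Delta(\bar c)$. From $r<_K v$ we get $u<_K u'$. So $u'$ supports $\Delta(\bar c)$ by Claim A and (P).

In both cases we have a state. The final assertion of the proposition is clear from the construction. ∎

### Runs

Let $d$ be a derivation given by Lemma 8, and let $K\ge1$ bound its ranks. Put
$$C=M_{K+3}[\,2|d|-1\,].$$
After removing the zero row at the bottom, $C$ has $K+2$ rows, and its column $j$ is $(j,\dots,j)$. So $d$ fits at $0$. The standard matrix $C$, the empty store, $d$ and $u=0$ form a state.

Iterating Proposition 9 from this state gives the *run of $d$ with oracle $f$*. The step is computable in $f$, and its verification is finite combinatorics. It can therefore be carried out in $\mathsf{ACA}_0$, and in $\mathsf{PA}$ when $f$ is the zero function.

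## 6. Proofs of the theorems

For a primitive recursive relation $\prec$ with characteristic function $\chi$, let
$$\Theta_\prec=\{S(y)=y',\ f(y)=a,\ f(y')=b,\ \chi(b,a)=0\}.$$
This goal says that $f$ fails to be $\prec$-descending at $y$. If $\mathsf Z_2$ proves that $\prec$ is well-founded, then Lemma 8 applies to $\Theta_\prec$. A numerical parameter of $\prec$ can be specified by adding successor literals to the goal.

### Proof of Theorem 1

Let $o(A)$ be the order type of BMS below $A$. Since BMS is a well-order [12], for nonempty $A$ we have
$$o(A)=\sup_n\,(o(A[n])+1).$$
Also $M_{N+1}[1]=M_N$, so $|\mathrm{BMS}|=\sup_N o(M_N)$.

*Upper bound.* The finite sequences of expansions from $M_N$ form a primitive recursive tree of rank $o(M_N)$. By Proposition 7, $\mathsf Z_2$ proves that its Kleene–Brouwer order is a well-order. That order has type at least $o(M_N)$. Hence $|\mathrm{BMS}|\le|\mathsf Z_2|$.

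*Lower bound.* Let $\prec$ be a primitive recursive order of type $\alpha$ that $\mathsf Z_2$ proves to be a well-order. Take $d$ and $C$ for the goal $\Theta_\prec$.

Regard a finite $\prec$-descending sequence $\sigma$ as a partial oracle with domain $\{0,\dots,|\sigma|-1\}$. The run with oracle $\sigma$ is finite, because the pair consisting of $o(A)$ and the size of the current derivation decreases lexicographically at each step. It cannot end at Stop, because $\sigma$ is descending. So it ends by asking for a value $f(q_\sigma)$ with $q_\sigma\ge|\sigma|$. Let $A_\sigma$ and $d_\sigma$ be its last matrix and derivation, and put
$$\mu(\sigma)=\omega^2\cdot o(A_\sigma)+\omega\cdot|d_\sigma|+(q_\sigma-|\sigma|).$$

Let $\tau$ be a descending sequence that properly extends $\sigma$. The run for $\tau$ extends the run for $\sigma$. Either it makes a further step, or it ends in the same state with $q_\tau=q_\sigma$. In both cases $\mu(\tau)<\mu(\sigma)$.

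The tree of finite descending sequences has rank $\alpha$. Therefore
$$\alpha\le\mu(\varnothing)<\omega^2\cdot(o(C)+1)\le\omega^2\cdot|\mathrm{BMS}|.$$
Apply this to the lexicographic product of type $\omega^2\cdot\alpha$, which is also provably a well-order. We get $\omega^2\cdot\alpha<\omega^2\cdot|\mathrm{BMS}|$, so $\alpha<|\mathrm{BMS}|$. Hence $|\mathsf Z_2|\le|\mathrm{BMS}|$. ∎

### Proof of Theorem 2

Work in $\mathsf{ACA}_0$. The sentences in Proposition 7 are $\Pi^1_1$, so $\Pi^1_1$-reflection for $\mathsf Z_2$ implies $\mathrm{WF}(\mathrm{BMS})$.

Conversely, suppose that $\mathsf Z_2$ proves a false $\Pi^1_1$ sentence. By the Kleene normal form theorem, that sentence is uniformly and provably equivalent to the well-foundedness of a member $\prec$ of a fixed primitive recursive family of relations. So Lemma 8 gives a derivation for the goal $\Theta_\prec$, although there is a total $\prec$-descending function $f$.

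With this oracle, alternatives 1 and 2 of Proposition 9 never occur, so the run is infinite. Steps that keep the matrix decrease the size of the derivation. Hence infinitely many steps perform expansions. They give an infinite sequence of expansions from the standard matrix $C$, and $\mathrm{WF}(\mathrm{BMS})$ fails. ∎

### Proof of Theorem 3

Work in $\mathsf{PA}$, and first assume (2). For each standard $A_0$, termination of its sequence is a $\Sigma^0_1$ sentence. By Proposition 7 it is provable in $\mathsf Z_2$, so it is true.

Now assume (1), and let $\mathsf Z_2$ prove a $\Sigma^0_1$ sentence. Using Kleene's $T$-predicate, write the sentence as $\exists\bar y\bigwedge\Theta$, in a fixed finite language and without $f$. Lemma 8 gives a derivation without Ind. Run it with the zero function as oracle. All expansions in this run have index $0$ or $1$.

Apply (1) to the initial matrix $C$. By Lemma 6, the number of expansions in the run is bounded. All other steps decrease the size of the derivation, so the run is finite. As the oracle is total, the run ends at Stop. Thus the sentence is true, which proves (2).

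Since $\mathsf Z_2$ is sound, (1) is true. By Gödel's second incompleteness theorem, it is not provable in $\mathsf Z_2$.

Finally, suppose that a provably total recursive function of $\mathsf Z_2$ bounded the number of steps. The assertion that its values are such bounds is a true $\Pi^0_1$ sentence $\eta$. Then $\mathsf Z_2+\eta$ would prove (1), and hence (2). But (2) and $\eta$ together imply the consistency of $\mathsf Z_2+\eta$. This again contradicts the second incompleteness theorem. ∎

The argument does not optimize the number of rows. It leaves open the exact order type of the $N$-row matrices for each fixed $N\ge3$.
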